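\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defin}[lem]{Definition}
\newtheorem*{condTP}{Condition (TP)}
\newtheorem*{condCr}{Condition (Cross)}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step} #1. #2\\}

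\title[Superconducting networks at the percolation threshold]{Divergence of the effective conductivity of random superconducting networks at the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give conductance $M\ge1$ to the open edges of Bernoulli percolation on $\Z^d$ and conductance $1$ to the closed ones. For $M=\infty$ this is the random superconducting network, whose effective conductivity $\sigma$ is predicted to diverge as $p\uparrow p_c$. Duerinckx and Gloria showed that moment bounds on the size of clusters keep such effective coefficients finite. We follow this variational link between clusters and energy up to the threshold, and use it for lower bounds as well. Set $\Lambda=\min\{M,(p_c-p)^{-1}\}$. In high dimensions we prove $\sigma\asymp\log\Lambda$, which confirms the mean-field value $s=0$ of the superconductivity exponent. In dimensions $3$, $4$ and $5$ we prove that $\sigma$ diverges faster than every power of $\log\Lambda$. If critical crossing probabilities stay away from one, this improves to a power of $\Lambda$.
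\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper studies the mixture of a normal conductor with a much better one, when the latter is about to percolate. In the standard model, each edge of $\Z^d$ is independently a perfect conductor with probability $p$, and has unit conductance otherwise. The effective conductivity $\sigma$ is finite for $p<p_c$, and is predicted to blow up like $(p_c-p)^{-s}$, see~\cite{ES76,Straley77}. The same quantity is the dielectric constant of a metal--insulator composite, and de Gennes~\cite{deGennes79} proposed it as a model for the viscosity of a sol near the gel point. Simulations give $s\approx0.75$ in three dimensions~\cite{HDV84}. Mean-field theory gives $s=0$, understood as a logarithmic divergence~\cite{Stephen78}, and this is the expected behavior above six dimensions.

In the plane, duality turns the problem into that of a resistor network just above the threshold, for which power-law bounds are classical~\cite{Kesten82,CC86}. There is no such reduction for $d\ge3$. The rigorous works that we know concern either the resistor network above $p_c$, see~\cite{CC86} and the recent high-dimensional results of Gu, Hutchcroft and Li~\cite{GHL26}, or conditions under which stiff inclusions have a finite effective coefficient~\cite{JKO94,DG21}. To our knowledge, it had not been proved in any dimension $d\ge3$ that $\sigma$ is unbounded on $[0,p_c)$. There is no infinite cluster at $p_c$ in high dimensions, nor in dimension three according to the preprint~\cite{OAI26}, so the divergence has to come from finite clusters.

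Our starting point is an idea of Duerinckx and Gloria~\cite{DG21}. In the variational problem for a medium with stiff inclusions, they truncate test fields around whole clusters of inclusions, at a cost that depends only on the size of each cluster. Finiteness of the effective coefficient thus becomes a question about moments of clusters, to be answered by percolation theory, and the field between close inclusions never has to be described. They work well inside the subcritical phase. We apply their truncation up to $p_c$, and we show conversely that large clusters force a cost on every test field. This has two outcomes.
\begin{enumerate}[$\bullet$]
\item In high dimensions the truncation of~\cite{DG21} turns out to be optimal up to a constant, and $\sigma$ is of order $\log\frac1{p_c-p}$, see Theorem~\ref{th:high}. The lower bound comes from a dual construction: currents are sent through the clusters at no cost and are then made divergence-free through the surrounding lattice.
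\smallskip
\item For $3\le d\le5$ the divergence is faster than every power of the logarithm, see Theorem~\ref{th:low}. The proof rests on an alternative. If clusters have dimension at most about $d-2$, criticality makes them so numerous that the dual construction already gives a power law. If their dimension is larger, then at many scales a single cluster obstructs the field in a whole cube, and these obstructions multiply.
\end{enumerate}
Both results also cover a finite contrast between the two phases, including at $p=p_c$.

Besides~\cite{DG21}, we borrow the tree-graph inequalities of Aizenman and Newman~\cite{AN84}, Hutchcroft's tightness argument for the largest cluster~\cite{Hutchcroft21}, and the idea of the multiscale Poincar\'e inequality of Armstrong, Kuusi and Mourrat~\cite{AKM19}. That mean-field behavior must fail below six dimensions was shown for the geometric exponents of percolation in~\cite{CC87}, by a different argument.

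\section{Main results}
\subsection{The network}
Let $d\ge3$. Two points of $\Z^d$ are joined by an edge when their difference lies in a set $\Zc$. This is either the set of the $2d$ unit vectors (the \emph{nearest-neighbor} model) or the set $\{z:0<\max_i|z_i|\le L\}$ (the \emph{spread-out} model). Under $\Pm=\Pm_p$, edges are independently open with probability $p$, and $p_c$ is the critical probability. Given $1\le M<\infty$, set $a(e)=M$ if $e$ is open and $a(e)=1$ otherwise.

For a stationary field $\phi$ with $\E[\phi(0)^2]<\infty$, we write $u(x)=x_1+\phi(x)$ and
\[\Ec(\phi):=\frac12\sum_{z\in\Zc}\E\big[a(0,z)\,|u(z)-u(0)|^2\big].\]
The effective conductivity of the network is given by the usual formula of homogenization theory~\cite{Kunnemann83,JKO94},
\begin{equation}\label{eq:sigma}
\sigma(p,M):=\inf_\phi\Ec(\phi),\qquad\sigma(p,\infty):=\lim_{M\uparrow\infty}\sigma(p,M).
\end{equation}
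By weak compactness, $\sigma(p,\infty)$ is the least energy of a stationary gradient field that has mean $e_1$ and vanishes on all open edges. It is thus the scalar lattice counterpart of the effective viscosity in~\cite{DG21}. For $p\le p_c$ and $1\le M\le\infty$, the distance to the singular point $(p_c,\infty)$ is measured by
\[\Lambda:=\min\big\{M,(p_c-p)^{-1}\big\}\in[1,\infty].\]

\subsection{Above six dimensions}
We use the standard hypothesis of high-dimensional percolation.

\begin{condTP}
We have $d>6$, and there is a constant $C_0$ such that
\[C_0^{-1}(1+|x|)^{2-d}\le\Pm_{p_c}[0\leftrightarrow x]\le C_0(1+|x|)^{2-d}\qquad\text{for all $x\in\Z^d$}.\]
\end{condTP}

This is a theorem for the nearest-neighbor model with $d\ge11$, see~\cite{FH17}, and for the spread-out model with $d>6$ and $L$ large, see~\cite{HHS03}. In these cases the next result is unconditional.

\begin{mainthm}[Logarithmic divergence in high dimensions]\label{th:high}
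Under Condition~\emph{(TP)}, there is a constant $C$ such that, for all $p\le p_c$ and $1\le M\le\infty$,
\[\tfrac1C\log(1+\Lambda)\le\sigma(p,M)\le C\log(1+\Lambda).\]
In particular, $\sigma(p,\infty)\asymp\log\frac1{p_c-p}$ as $p\uparrow p_c$, and $\sigma(p_c,M)\asymp\log M$ as $M\uparrow\infty$.
\end{mainthm}

\subsection{Below six dimensions}
Our main statement in low dimensions needs no hypothesis. We can strengthen it under the following condition, which is of the type postulated in~\cite{BCKS99} to derive hyperscaling. It is believed to hold for $d<6$, but is not known for $d=3,4,5$.

\begin{condCr}
There are an integer $A\ge2$ and $\eta>0$ such that
\[\Pm_{p_c}[B_r\leftrightarrow\partial B_{Ar}]\le1-\eta\qquad\text{for all integers $r\ge1$}.\]
\end{condCr}

\begin{mainthm}[Faster divergence in low dimensions]\label{th:low}
Consider the nearest-neighbor model with $3\le d\le5$. There are constants $c,C>0$ such that the following holds for all $p\le p_c$ and $1\le M\le\infty$ with $\Lambda\ge C$.
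\begin{enumerate}[(i)]
\item We have $\sigma(p,M)\ge\exp\big(c(\log\log\Lambda)^2\big)$. In particular $\sigma(p_c,\infty)=\infty$, and $\sigma(p,\infty)$ grows faster than every power of $\log\frac1{p_c-p}$ as $p\uparrow p_c$.
\item If Condition~\emph{(Cross)} holds, then $\sigma(p,M)\ge\Lambda^c$.
\end{enumerate}
\end{mainthm}

The mean-field law therefore holds above six dimensions and fails below. We do not obtain the power law in~(ii) unconditionally. We also leave open the case $d=6$, and the nearest-neighbor model with $7\le d\le10$, for which we know no proof of (TP).

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item Norms and diameters are taken in the supremum norm unless stated otherwise. We set $\jb x=\max\{1,|x|\}$, $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$, $B_r=B_r(0)$, and $\partial B_r=B_r\setminus B_{r-1}$. The discrete gradient is $\nabla_iv(x)=v(x+e_i)-v(x)$.
\item A \emph{cube of level $j\ge0$} is a set $2^jz+\{0,\dots,2^j-1\}^d$ with $z\in\Z^d$. The one containing $x$ is $Q_j(x)$. The average of $v$ on $Q$ is $(v)_Q$, and $E_jv(x):=(v)_{Q_j(x)}$.
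\item An \emph{open connected set} is the vertex set of a connected graph made of open edges. The cluster of $0$ is $\Cc$. We let $\Kc_R$ be the set of points joined to $0$ by an open path of diameter at most $R$; it is an open connected set contained in $B_R$. We write $\tau_R(y)=\Pm[y\in\Kc_R]$ and $\chi_R=\E[|\Kc_R|]$.
\item Constants $c,C>0$, and those implicit in $\lesssim$ and $\gtrsim$, depend only on the model and on the conditions assumed. We use the Harris and BK inequalities~\cite{Grimmett99} freely.
\item In the proofs, $p\le p_c$, $M<\infty$, and $\sigma=\sigma(p,M)$. The case $M=\infty$ follows by taking the limit in~\eqref{eq:sigma}.
\end{enumerate}

\section{Truncation around clusters and its dual}
This section gives two variational bounds on $\sigma$ in terms of clusters. The first is the lattice version of the truncation in~\cite[Section~5]{DG21}.

\begin{lem}[Truncation around clusters]\label{lem:upper}
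For all $R\ge1$,
\[\sigma\lesssim1+\E\big[(\diam\Cc)^2\,\one_{\diam\Cc\le R}\big]+M\,\Pm[\diam\Cc>R].\]
\end{lem}

\begin{proof}
On each cluster of diameter at most $R$, let $u$ be the average of $x_1$ over that cluster. Elsewhere let $u=x_1$. Then $\phi=u-x_1$ is stationary and $|\phi(0)|\le(\diam\Cc)\one_{\diam\Cc\le R}$. On an open edge $\{0,z\}$ we have $|u(z)-u(0)|\lesssim\one_{\diam\Cc>R}$. On a closed one we have $|u(z)-u(0)|\lesssim1+|\phi(0)|+|\phi(z)|$. It remains to insert $\phi$ in~\eqref{eq:sigma}.
\end{proof}

For the second bound, every connected pair $x,x+y$ exchanges a current $T(y)$ through its cluster. Below, $\Gamma$ measures the mean flux so created, and $\Vc$ bounds the energy needed to remove the divergence.

\begin{lem}[Dual bound]\label{lem:dual}
Let $1\le R\le M^{1/(4d)}$, let $T:\Z^d\to[-1,1]$ be odd, and set
\[\Gamma:=\sum_yy_1T(y)\,\tau_R(y),\qquad
\Vc:=\sum_{z,y,y'}\jb z^{2-d}\,|T(y)T(y')|\;\Pm\big[y,\,z,\,z+y'\in\Kc_{2R}\big].\]
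Then $\sigma\gtrsim\Gamma^2/(1+\Vc)$.
\end{lem}

\begin{proof}
Fix a stationary field $\phi$ and write $\Ec=\Ec(\phi)$. Since $\nabla\phi$ has mean zero,
\begin{equation}\label{eq:energy}
\E[|\nabla\phi|^2]+\E[|\nabla u|^2]\lesssim\Ec,\qquad
\E\big[\one_{\{x,x'\}\text{ open}}\,|u(x)-u(x')|^2\big]\lesssim\Ec/M.
\end{equation}
Let $F(x,y)$ be the event that $x$ and $x+y$ are joined by an open path of diameter at most~$R$, and define the stationary field $h(x):=\sum_yT(y)\one_{F(x,y)}$.

\step1{Testing with $h$.}
We have $F(x,y)=F(x+y,-y)$ and $T$ is odd. By stationarity, this gives $\E[h(0)]=0$ and
\[2\,\E[h(0)\phi(0)]=\sum_yT(y)\,\E\big[\one_{F(0,y)}(\phi(0)-\phi(y))\big]
=\Gamma-\sum_yT(y)\,\E\big[\one_{F(0,y)}(u(y)-u(0))\big].\]
On $F(0,y)$, the difference $|u(y)-u(0)|$ is at most the sum of the absolute increments of $u$ over the open edges of $B_R$. By~\eqref{eq:energy}, the last sum above is $O(R^{2d}(\Ec/M)^{1/2})$. Hence
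\begin{equation}\label{eq:test}
|\Gamma|\lesssim|\E[h(0)\phi(0)]|+\Ec^{1/2}.
\end{equation}

\step2{Energy of $h$.}
The field $h$ is bounded and centered, with a finite range of dependence. Its spectral measure thus has a continuous density, with Fourier coefficients $\Cov(h(0),h(z))$. Apply the Cauchy--Schwarz inequality in the spectral representation of the shifts, with the symbol of the lattice Laplacian as weight. This gives
\[|\E[h(0)\phi(0)]|^2\lesssim\E[|\nabla\phi|^2]\sum_zG(z)\Cov(h(0),h(z)),\]
where $0\le G(z)\lesssim\jb z^{2-d}$ is the lattice Green function.

The events $F=F(0,y)$ and $F'=F(z,y')$ are increasing. If both occur but not disjointly, two paths realizing them share an edge, and so $y,z,z+y'\in\Kc_{2R}$. The Harris and BK inequalities then yield
\[0\le\Cov(\one_F,\one_{F'})\le\Pm\big[y,\,z,\,z+y'\in\Kc_{2R}\big].\]
Therefore $|\E[h(0)\phi(0)]|^2\lesssim\Ec\,\Vc$. With~\eqref{eq:test} we get $\Gamma^2\lesssim\Ec(1+\Vc)$, and we take the infimum over $\phi$.
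\end{proof}

Criticality will enter through the following comparison.

\begin{lem}\label{lem:crit}
If $\Lambda$ is large enough and $2\le R\le\Lambda^{1/(4d)}$, then $\tau_R(y)\ge\frac12\Pm_{p_c}[y\in\Kc_R]$ for all $y$. In the nearest-neighbor model, we also have $\chi_R\gtrsim R$.
\end{lem}

\begin{proof}
An increasing event $F$ that depends on $k$ edges satisfies $\Pm_p[F]\ge(p/p_c)^k\,\Pm_{p_c}[F]$, by thinning. Here $k\lesssim R^d\le\Lambda^{1/4}$ and $p_c-p\le\Lambda^{-1}$, which proves the first claim. Next, for every integer $r\ge1$, the finite-size criterion for subcriticality (see~\cite{DCT16}) fails at $p_c$, and this means in particular that
\[\sum_{y\in\partial B_r}\Pm_{p_c}[0\leftrightarrow y\text{ inside }B_r]\ge\tfrac1{2d}.\]
Summing over $r\le R/2$ proves the second claim.
\end{proof}

\section{High dimensions: proof of Theorem~\ref{th:high}}
Set $g(x)=\jb x^{2-d}$, so that $\Pm[0\leftrightarrow x]\lesssim g(x)$ by (TP). We use the elementary bound
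\begin{equation}\label{eq:conv}
\jb\cdot^{-a}*\jb\cdot^{-b}\lesssim\jb\cdot^{d-a-b}\qquad\text{if $a,b<d<a+b$}.
\end{equation}
As $d>6$, it gives $g*g\lesssim\jb\cdot^{4-d}$ and $g*g*g\lesssim\jb\cdot^{6-d}$. In particular the triangle condition holds.

\step1{Upper bound.}
Under (TP), Kozma and Nachmias~\cite{KN11} proved that $\Pm_{p_c}[\diam\Cc>r]\lesssim r^{-2}$, and the same bound follows for $p\le p_c$. Lemma~\ref{lem:upper} with $R=\sqrt M$ thus gives $\sigma\lesssim\log(1+M)$.

For $p<p_c$, set $\chi=\E[|\Cc|]$. By~\cite{AN84}, we have $\E[|\Cc|^3]\le3\chi^5$, and the triangle condition implies $\chi\lesssim(p_c-p)^{-1}$. Hence $\Pm[\diam\Cc>r]\lesssim\min\{r^{-2},\chi^5r^{-3}\}$. Letting $R\uparrow\infty$ in Lemma~\ref{lem:upper}, we find
\[\sigma\lesssim1+\sum_{r\ge1}\min\{r^{-1},\chi^5r^{-2}\}\lesssim\log\big(1+(p_c-p)^{-1}\big).\]

\step2{Choice of the currents.}
We turn to the lower bound. Since $\sigma\ge1$, we may assume that $\Lambda$ is large. We apply Lemma~\ref{lem:dual} with
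\[R=\Lambda^{1/(4d)},\qquad\rho=\sqrt R,\qquad T(y)=y_1\jb y^{-4}\,\one_{|y|\le\rho}.\]
Let $|y|\le\rho$. If $0\leftrightarrow y$ but $y\notin\Kc_R$, then a self-avoiding open path from $0$ to $y$ visits a point $w$ with $R/2<|w|\le R/2+C$. By the BK inequality, this has probability at most $CR^{d-1}R^{4-2d}=CR^{3-d}$ at $p_c$. This is much smaller than $g(y)\ge R^{1-d/2}$. Condition (TP) and Lemma~\ref{lem:crit} therefore give $\tau_R(y)\gtrsim g(y)$, and so
\begin{equation}\label{eq:Gam-high}
\Gamma\gtrsim\sum_{|y|\le\rho}y_1^2\,\jb y^{-2-d}\gtrsim\log\rho.
\end{equation}

\step3{Proof that $\Vc\lesssim\log\rho$.}
We have $|T|\le\min\{\jb\cdot^{-3},\rho\jb\cdot^{-4}\}$, so~\eqref{eq:conv} yields
\[|T|*g\lesssim f:=\min\{\jb\cdot^{-1},\rho\jb\cdot^{-2}\}.\]
The tree-graph inequality~\cite{AN84} bounds the probability that four points lie in one cluster by a sum over their three pairings. In each term, one pair is joined to a point $w$, the other to a point $w'$, and $w$ is joined to $w'$, each of the five connections contributing a two-point function. We apply it to $0,y,z,z+y'$ and sum over $y,y'$. This gives $\Vc\lesssim\Vc_1+\Vc_2+\Vc_3$, where
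\begin{align*}
\Vc_1&=\sum_{z,w,w'}g(z)\,g(w)\,g(w-z)\,g(w-w')\,f(w')\,f(w'-z),\\
\Vc_2&=\sum_{z,w,w'}g(z)\,g(w)\,g(w-w')\,g(w'-z)\,f(w)\,f(w'-z),\\
\Vc_3&=\sum_{z,w,w'}g(z)\,g(w)\,g(w-w')\,g(w'-z)\,f(w')\,f(w-z).
\end{align*}
In each sum, a change of variables preserves the product of the factors $g$ and exchanges the two factors $f$. It is $(z,w,w')\mapsto(-z,w-z,w'-z)$ for $\Vc_1$, and $(z,w,w')\mapsto(-z,w'-z,w-z)$ for the other two. Using $2ab\le a^2+b^2$, we obtain
\[\Vc_1\le\sum g\,(g*g)\,(g*f^2),\qquad\Vc_2\le\sum f^2g\,(g*g*g),\qquad\Vc_3\le\sum f^2(g*g)^2.\]
The functions $g\,(g*g)$, $f^2g\,(g*g*g)$ and $f^2(g*g)^2$ are all $O(\jb\cdot^{6-2d})$, hence summable. Finally, $f$ and $g$ are nonincreasing functions of $|x|$, so that
\[g(w-w')f(w')^2\le(gf^2)(w')+(gf^2)(w-w').\]
It follows that $\sup(g*f^2)\le2\sum gf^2\lesssim\log\rho$, and thus $\Vc\lesssim\log\rho$.

Together with~\eqref{eq:Gam-high} and Lemma~\ref{lem:dual}, this proves $\sigma\gtrsim\log\rho\gtrsim\log\Lambda$.\qed

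\section{Cluster estimates in low dimensions}
From now on we consider the nearest-neighbor model with $3\le d\le5$, and we fix
\[\delta:=\tfrac1{200},\qquad\gamma:=d-2+\delta,\qquad\gamma':=d-2+\tfrac\delta2.\]
For $n\ge1$ and a cube $Q$, define
\[X^n(Q):=\max\big\{|K\cap Q|\,:\,K\text{ open connected set with }\diam K\le2^n\big\}.\]
Let $m^n_j$ be the expectation of $X^n(Q)$ for a cube of level $j$. Then $m_0^n=1$ and $m^n_{j+1}\le2^dm^n_j$. We call $n$ \emph{thin} if
\[m_j^n\le2^{\gamma j+\delta n}\qquad\text{for all $0\le j\le n$},\]
and \emph{thick} otherwise. We begin with a variant, for sets of bounded diameter, of the universal tightness theorem of Hutchcroft~\cite{Hutchcroft21}.

\begin{lem}[Tightness]\label{lem:tight}
For every cube $Q$ of level $j$, all $n\ge1$ and all $t>0$,
\[\Pm[X^n(Q)>t\,m_j^n]\le Ce^{-t/C},\qquad\Pm[X^n(Q)<t\,m_j^n]\le Ct.\]
\end{lem}

At a thin level, the dual bound gives a power law directly.

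\begin{prop}[Thin levels]\label{prop:thin}
If $n$ is thin and large enough, and $2^{4dn}\le\Lambda$, then $\sigma\ge2^{\delta n}$.
\end{prop}

At a thick level, we find many cubes in which clusters are both massive and spread out.

\begin{defin}\label{def:stiff}
A cube $Q$ of level $j$ is \emph{$(\e,R)$-stiff} if, for every $\xi\in\R^d$, there is a probability measure $\mu$ on $Q$, carried by an open connected set of diameter at most $R$, such that
\begin{gather}
\mu(Q')\le\e^{-2}\,2^{-\gamma'(j-i)}\qquad\text{for all cubes $Q'\subset Q$ of level $i\le j$},\label{eq:frost}\\
\iint|\xi\cdot(x-y)|\,d\mu(x)\,d\mu(y)\ge\e^3\,2^j\,|\xi|.\label{eq:spread}
\end{gather}
\end{defin}

\begin{prop}[Thick levels]\label{prop:thick}
There are constants $\alpha,\e_0>0$ with the following property. For every thick $n$ there is a set $\Jc_n$ of at least $\delta n/4$ integers in $[\delta n/4,n]$ such that, whenever $2^{-\delta n/12}\le\e\le\e_0$, each cube with level in $\Jc_n$ is $(\e,2^n)$-stiff with probability at least $1-C\e^\alpha$.
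\end{prop}

\subsection{Proof of Lemma~\ref{lem:tight}}
Write $X=X^n(Q)$, and let $k,\ell\ge1$ be integers. A tree in $\Z^d$ with at least $2dk\ell$ vertices in $Q$ contains $k$ disjoint subtrees with at least $\ell$ vertices in $Q$ each. To see this, root the tree and choose a vertex, as far as possible from the root, whose subtree of descendants has at least $\ell$ vertices in $Q$. That subtree has at most $1+2d(\ell-1)\le2d\ell$ of them, so we can remove it and repeat. Passing to a subtree does not increase the diameter. The BK inequality thus gives
\begin{equation}\label{eq:split}
\Pm[X\ge2dk\ell]\le\Pm[X\ge\ell]^k.
\end{equation}

Let $\ell_0\ge1$ be the largest integer with $\Pm[X\ge\ell_0]\ge\frac12$. By~\eqref{eq:split} with $\ell=2\ell_0$, we have $\Pm[X\ge4dk\ell_0]\le2^{-k}$. Hence $\frac12\ell_0\le m_j^n\lesssim\ell_0$, and the first bound follows.

For the second, it suffices to show $\Pm[X<t\ell_0]\lesssim t$. We may assume $t\le\frac1{4d}$, and also $t\ell_0>1$ since $X\ge1$. Take $\ell=\lceil t\ell_0\rceil\le2t\ell_0$ and $k=\lfloor\frac1{4dt}\rfloor$. Then $2dk\ell\le\ell_0$, so~\eqref{eq:split} gives $\Pm[X\ge\ell]\ge2^{-1/k}\ge1-Ct$.\qed

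\subsection{Proof of Proposition~\ref{prop:thin}}
The argument has two steps, in which we estimate the quantities $\Gamma$ and $\Vc$ of Lemma~\ref{lem:dual}.

\step1{Choice of the currents.}
There is a power of two $R\in[2^{n/2},2^{n-2}]$ such that $\chi_{2R}\le8^d\chi_R$. Otherwise we would have $\chi_{2^{n-1}}\ge8^{d(n/2-2)}$, which exceeds $|B_{2^{n-1}}|$ for large $n$. By Lemma~\ref{lem:crit}, $\chi_R\gtrsim2^{n/2}$. By the pigeonhole principle, there is a power of two $\rho\le R$ such that the shell $S=\{y:\rho\le|y|<2\rho\}$ satisfies
\[\sum_{y\in S}\tau_R(y)\gtrsim\chi_R/n.\]
As $|S|\lesssim\rho^d$, this forces $\rho\ge2^{n/(3d)}$ for large $n$. We apply Lemma~\ref{lem:dual} with this $R$ and with $T(y)=\frac{y_1}{2\rho}\one_S(y)$. By lattice symmetry,
\begin{equation}\label{eq:Gam-thin}
\Gamma=\frac1{2\rho}\sum_{y\in S}y_1^2\,\tau_R(y)\gtrsim\frac{\rho\,\chi_R}n.
\end{equation}

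\step2{Bound on $\Vc$ and conclusion.}
Write $K=\Kc_{2R}$. This is an open connected set of diameter at most $4R\le2^n$, and
\[\Vc\le\E[Z],\qquad Z:=\sum_{z\in K}\jb z^{2-d}\,|K\cap B_{2\rho}|\,|K\cap B_{2\rho}(z)|.\]
Consider the event that $X^n(Q)\le n^2m_j^n$ for all $j\le n$ and all cubes $Q$ of level $j$ that meet $B_{2R}$. By Lemma~\ref{lem:tight}, its complement has probability at most $Cn2^{dn}e^{-n^2/C}$. Since $Z\lesssim2^{3dn}$, the complement contributes at most $1$ to $\E[Z]$. On the event, thinness gives
\[|K\cap B_r(x)|\lesssim Hr^{d-2}\qquad\text{for all $x$ and $1\le r\le2^n$},\qquad H:=n^2\,2^{2\delta n}.\]
Summing over dyadic shells, we get $\sum_{z\in K}\jb z^{2-d}\lesssim nH$, and therefore
\[Z\lesssim nH\,|K|\min\{|K|,H\rho^{d-2}\}\le nH^{3/2}\rho^{(d-2)/2}\,|K|^{3/2}.\]

If $y,y'\in K$, take self-avoiding open paths of diameter at most $2R$ from $0$ to $y$ and to~$y'$. Let $w$ be the last point of the second path that lies on the first. Then $w$ is joined to $0$, $y$ and $y'$ by three edge-disjoint open paths of diameter at most $2R$. The BK inequality gives $\E[|K|^2]\le\chi_{2R}^3$, whence
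\[\E[|K|^{3/2}]\le\big(\E[|K|]\,\E[|K|^2]\big)^{1/2}\le\chi_{2R}^2\lesssim\chi_R^2.\]
Thus $1+\Vc\lesssim nH^{3/2}\rho^{(d-2)/2}\chi_R^2$. Combining this with~\eqref{eq:Gam-thin} and Lemma~\ref{lem:dual}, we find
\[\sigma\gtrsim n^{-6}\,2^{-3\delta n}\,\rho^{(6-d)/2}.\]
As $d\le5$, we have $\rho^{(6-d)/2}\ge2^{n/30}$. Since $\frac1{30}-3\delta>\delta$, the claim follows for large $n$.\qed

\subsection{Proof of Proposition~\ref{prop:thick}}
We drop the superscript $n$ from $X^n$ and $m_j^n$.

\step1{Choice of the levels.}
Set $b_j=\log_2m_j-\gamma j$. Then $b_0=0$, $b_{j+1}\le b_j+2$, and $\max_{j\le n}b_j>\delta n$. Let $\Jc_n$ be the set of integers $j\in[\delta n/4,n]$ with $b_j=\max_{i\le j}b_i$. The running maximum of $(b_j)$ is less than $\delta n/2$ for $j<\delta n/4$. Afterwards it increases only at elements of $\Jc_n$, each time by at most $2$. Hence $|\Jc_n|\ge\delta n/4$. For $j\in\Jc_n$ we have
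\begin{equation}\label{eq:record}
m_i\le2^{-\gamma(j-i)}m_j\qquad\text{for all $i\le j$}.
\end{equation}

\step2{Construction of one measure.}
Let $Q$ have level $j\in\Jc_n$. By Lemma~\ref{lem:tight}, outside an event of probability at most
\[C\e+C\sum_{k\ge0}2^{dk}\exp\big(-\tfrac1C\e^{-1}2^{\delta k/2}\big)\lesssim\e,\]
we have $X(Q)\ge\e m_j$, and $X(Q')\le\e^{-1}2^{\delta(j-i)/2}m_i$ for all cubes $Q'\subset Q$ of level $i\le j$. Let then $K$ realize the maximum in $X(Q)$, and let $\mu$ be uniform on $K\cap Q$. By~\eqref{eq:record}, this measure satisfies~\eqref{eq:frost}.

Set $r=c_0\e^22^j$ for a small constant $c_0$. Since $2^j\ge\e^{-3}$, we have $r\ge1$ if $\e_0$ is small. As $\gamma'\ge1$, property~\eqref{eq:frost} gives $\mu(B_r(x))\lesssim\e^{-2}2^{-j}r=c_0$ for all $x$. We fix $c_0$ so that this mass is at most $\frac12$. Then
\begin{equation}\label{eq:far}
(\mu\otimes\mu)\{|x-y|>r\}\ge\tfrac12.
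\end{equation}

\step3{All directions.}
Cover the Euclidean unit sphere by $N_0=N_0(d)$ sets $O$ of Euclidean diameter at most $\frac1{2\sqrt d}$. Let $F_O$ be the event that some probability measure $\mu$ on $Q$, carried by an open connected set of diameter at most $2^n$, satisfies~\eqref{eq:frost} and
\[(\mu\otimes\mu)\big\{|x-y|>r,\ \tfrac{x-y}{|x-y|_2}\in O\big\}\ge\tfrac1{2N_0}.\]
These events are increasing, and by~\eqref{eq:far} their union has probability at least $1-C\e$. By the Harris inequality, one of them fails with probability at most $(C\e)^{1/N_0}$. Fix this $O$, and let $\mathfrak G$ be the group of signed permutations of the coordinates. By the symmetries of~$Q$, with probability at least $1-C\e^{1/N_0}$, the events $F_{\mathfrak gO}$ occur for all $\mathfrak g\in\mathfrak G$.

Let $\xi\in\R^d$ and $e\in O$. The average of $(\xi\cdot\mathfrak ge)^2$ over $\mathfrak G$ is $|\xi|_2^2/d$. So there is $\mathfrak g$ with $|\xi\cdot\mathfrak ge|\ge|\xi|_2/\sqrt d$, and then $|\xi\cdot e'|\ge|\xi|_2/(2\sqrt d)$ for all $e'\in\mathfrak gO$. For the measure provided by $F_{\mathfrak gO}$, the left-hand side of~\eqref{eq:spread} is at least $c\,r|\xi|$. This exceeds $\e^32^j|\xi|$ if $\e_0$ is small. The proposition follows with $\alpha=1/N_0$.\qed

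\section{Low dimensions: proof of Theorem~\ref{th:low}}
We first show that each stiff cube raises the energy by a fixed factor, and then we count stiff cubes. The field may concentrate in places with few stiff cubes. To control this, we work with an exponent $q<2$ and apply H\"older's inequality at the end. Fix
\[q:=2-\tfrac\delta4,\qquad\beta:=\frac{d-\gamma'}q<1,\qquad\theta:=2^{\beta-1}<1.\]

\subsection{Energy cost of stiff cubes}
The following is a trace version of the multiscale Poincar\'e inequality of~\cite{AKM19}.

\begin{lem}\label{lem:trace}
Let $Q$ be a cube of level $j\ge1$, let $0<\e\le1$, and let $\mu$ be a probability measure on $Q$ that satisfies~\eqref{eq:frost}. For every function $v$,
\[\int|v-(v)_Q|\,d\mu\lesssim\e^{-2}\,2^j\sum_{l=0}^{j-1}\theta^{j-l}\,\big(|E_l\nabla v|^q\big)_Q^{1/q}.\]
\end{lem}

\begin{proof}
Let $Q'$ be a cube of level $i\ge1$, and let $Q^-$ and $Q^+=Q^-+2^{i-1}e_k$ be two adjacent cubes of level $i-1$ in it. Telescoping in direction $e_k$ gives
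\[\sum_{Q^+}v-\sum_{Q^-}v=\sum_{Q'}\psi\,\nabla_kv,\qquad\psi(x):=\sharp\{0\le t<2^{i-1}:x-te_k\in Q^-\}.\]
We have $0\le\psi\le2^{i-1}$, and $\psi$ is $1$-Lipschitz on each cube of level $i-1$. Decompose
\[\psi=E_{i-1}\psi+\sum_{l\le i-2}(E_l\psi-E_{l+1}\psi).\]
The term of index $l\le i-1$ is constant on cubes of level $l$ and bounded by $2^{l+1}$. Hence
\[|(v)_{Q^+}-(v)_{Q^-}|\lesssim\sum_{l<i}2^l\,(|E_l\nabla v|)_{Q'}.\]
The same bound follows for $|E_{i-1}v-E_iv|$ on $Q'$. Summing over $i$, we get for $x\in Q$,
\[|v(x)-(v)_Q|\lesssim\sum_{l<j}2^l\sum_{l<i\le j}E_i|E_l\nabla v|(x).\]
For any $w\ge0$, Jensen's inequality and~\eqref{eq:frost} give
\[\int E_iw\,d\mu\le\Big(\int E_i(w^q)\,d\mu\Big)^{1/q}\le\e^{-2}\,2^{\beta(j-i)}\,(w^q)_Q^{1/q}.\]
It remains to note that $2^l\sum_{l<i\le j}2^{\beta(j-i)}\lesssim2^j\theta^{j-l}$.
\end{proof}

\begin{prop}\label{prop:gain}
Let $\e$ be small enough, let $2^{4dn}\le M$, and let $Q_*$ be a cube of level $n$. Let $N(x)$ be the number of $j\in\{1,\dots,n\}$ such that $Q_j(x)$ is $(\e,2^n)$-stiff. Then
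\[\sigma^{-1/2}\lesssim2^{-n}+\E\big[(e^{-\e^{11}N})_{Q_*}\big]^{\frac{2-q}{2q}}.\]
\end{prop}

\begin{proof}
In this proof, vectors carry the $\ell^q$ norm.

\step1{Truncation.}
Fix a stationary field $\phi$, with $u=x_1+\phi$ and $\Ec=\Ec(\phi)$. Set $\hat Q=Q_*+B_{2^n}$. On each cluster of the configuration restricted to $\hat Q$, replace $u$ by its average over that cluster, and call the result $\tilde u$. Then $\tilde u$ is constant on every open connected set of diameter at most $2^n$ that meets $Q_*$. Moreover, $|\tilde u-u|$ is bounded by the sum of the absolute increments of $u$ over the open edges of $\hat Q$. By~\eqref{eq:energy}, for $x\in\hat Q$,
\[\E[|\tilde u(x)-u(x)|^2]^{1/2}\lesssim2^{dn}(\Ec/M)^{1/2}\le2^{-n}\Ec^{1/2}.\]
Since $\E[\nabla u]=e_1$, we deduce
\begin{equation}\label{eq:tilde}
1\le\E\big[|(\nabla\tilde u)_{Q_*}|^q\big]^{1/q}+C2^{-n}\Ec^{1/2},\qquad\E\big[(|\nabla\tilde u|^2)_{Q_*}\big]\lesssim\Ec.
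\end{equation}

\step2{Gain in one stiff cube.}
On $Q_*$, define
\[W_0:=|\nabla\tilde u|^q,\qquad W_j:=(1-\theta)\,|E_j\nabla\tilde u|^q+\theta\,E_jW_{j-1}\quad(1\le j\le n).\]
Let $Q\subset Q_*$ have level $j\ge1$, and set $D=(\nabla\tilde u)_Q$. By induction,
\[(W_{j-1})_Q=\sum_{l<j}\pi_l\,(|E_l\nabla\tilde u|^q)_Q,\qquad\pi_0=\theta^{j-1},\quad\pi_l=(1-\theta)\theta^{j-1-l}\ \ (1\le l<j).\]
The weights $\pi_l$ sum to one, and $\theta^{j-l}\lesssim\pi_l$. View $Y=E_l\nabla\tilde u(x)$ as a random vector, with $l$ drawn from $\pi$ and $x$ uniform in $Q$, and let $\|\cdot\|$ be the corresponding $L^q$ norm. Then $Y$ has mean $D$ and $\|Y\|^q=(W_{j-1})_Q$. In particular, by Jensen's inequality,
\begin{equation}\label{eq:mono}
|E_j\nabla\tilde u|^q\le W_j\le E_jW_{j-1}.
\end{equation}

Suppose now that $Q$ is $(\e,2^n)$-stiff. Take the measure $\mu$ of Definition~\ref{def:stiff} for $\xi=D$, and set $v(x)=\tilde u(x)-D\cdot x$. As $\tilde u$ is constant on the support of $\mu$, we have $|D\cdot(x-y)|=|v(x)-v(y)|$ there. By~\eqref{eq:spread}, Lemma~\ref{lem:trace} and Jensen's inequality,
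\[\e^3\,2^j|D|\lesssim\int|v-(v)_Q|\,d\mu\lesssim\e^{-2}\,2^j\,\|Y-D\|.\]
We use the uniform convexity inequality of~\cite{BCL94}, valid in $L^q$ for $1<q\le2$:
\[\tfrac12\big(\|f+f'\|^2+\|f-f'\|^2\big)\ge\|f\|^2+(q-1)\|f'\|^2.\]
Take $f=\frac12(Y+D)$ and $f'=\frac12(Y-D)$. Since $f$ has mean $D$, we have $\|f\|\ge|D|$, and so
\[\|Y\|^2\ge|D|^2+\tfrac{q-1}2\|Y-D\|^2\ge(1+c\e^{10})|D|^2.\]
Thus $|D|^q\le(1-c\e^{10})(W_{j-1})_Q$. For small $\e$, the definition of $W_j$ then gives
\begin{equation}\label{eq:gain}
W_j\le e^{-\e^{11}}E_jW_{j-1}\qquad\text{on $Q$}.
\end{equation}

\step3{Iteration.}
We apply~\eqref{eq:gain} on stiff cubes and~\eqref{eq:mono} on the others, from level $n$ down to level $1$. The factor gained at level $j$ is constant on cubes of that level, so it commutes with $E_i$ for $i\le j$. We obtain
\[|(\nabla\tilde u)_{Q_*}|^q\le\big(e^{-\e^{11}N}|\nabla\tilde u|^q\big)_{Q_*}.\]
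Take expectations and use H\"older's inequality. As $e^{-\e^{11}N}\le1$, we get
\[\E\big[|(\nabla\tilde u)_{Q_*}|^q\big]\le\E\big[(e^{-\e^{11}N})_{Q_*}\big]^{1-q/2}\;\E\big[(|\nabla\tilde u|^2)_{Q_*}\big]^{q/2}.\]
Insert this in~\eqref{eq:tilde} and take the infimum over $\phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:low}(i)}
Let $n=\lfloor\frac1{4d}\log_2\Lambda\rfloor$, which we may assume large, and let $Q_*$ be a cube of level $n$. We must show $\sigma\ge\exp(c\log^2n)$. Define
\[n_l:=(12/\delta)^{l-1}\lceil\sqrt n\,\rceil\qquad(1\le l\le J),\]
where $J\gtrsim\log n$ is the largest index with $n_J\le n$. If some $n_l$ is thin, Proposition~\ref{prop:thin} gives $\sigma\ge2^{\delta\sqrt n}$, which is more than enough. We thus assume that all $n_l$ are thick, and we choose $\e=n^{-1/24}$.

\step1{One range of levels.}
Let $N_l(x)$ be the number of $j\in\Jc_{n_l}$ such that $Q_j(x)$ is $(\e,2^{n_l})$-stiff, and set $w_l=e^{-\e^{11}N_l}$. By Proposition~\ref{prop:thick} and Markov's inequality, $N_l(x)\ge\frac12|\Jc_{n_l}|\ge\delta\sqrt n/8$ with probability at least $1-C\e^\alpha$. Since $\e^{11}\sqrt n=n^{1/24}$, there is $c_1>0$ such that
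\begin{equation}\label{eq:stage}
\E[w_l(x)]\le n^{-c_1}\qquad\text{for all $x$ and $l$}.
\end{equation}

\step2{Decoupling the ranges.}
Set $\Pi_l=w_1\cdots w_l$ and $a_l=\E[(\Pi_l)_{Q_*}]$. The field $\Pi_l$ takes values in $[0,1]$ and is stationary under shifts by $2^{n_l}\Z^d$. Its value at $x$ depends only on the edges in $B_{2^{n_l+1}}(x)$. Hence, on a cube $Q$ of level $3n_l$, the average $(\Pi_l)_Q$ has mean $a_l$ and variance $O(2^{-2dn_l})$.

On the other hand, $w_{l+1}$ is constant on $Q$, because $\min\Jc_{n_{l+1}}\ge\delta n_{l+1}/4=3n_l$. With~\eqref{eq:stage}, we get
\[\E[(w_{l+1}\Pi_l)_Q]\le a_l\,n^{-c_1}+\E\big[|(\Pi_l)_Q-a_l|\big]\le a_l\,n^{-c_1}+C2^{-\sqrt n}.\]
Averaging over such cubes $Q\subset Q_*$ gives $a_{l+1}\le n^{-c_1}a_l+C2^{-\sqrt n}$, and therefore
\[a_J\le n^{-c_1J}+C2^{-\sqrt n}\le\exp(-c\log^2n).\]
The sets $\Jc_{n_l}$ are disjoint, so the count $N$ of Proposition~\ref{prop:gain} satisfies $N\ge\sum_lN_l$. That proposition now yields $\sigma\ge\exp(c\log^2n)$.\qed

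\subsection{Proof of Theorem~\ref{th:low}(ii)}
Let $n$ and $Q_*$ be as above. By Proposition~\ref{prop:thin}, we may assume that $n$ is thick. Fix an integer $k$ with $2^{k-2}\ge2A+2$, and a constant $\e>0$ so small that the failure probability in Proposition~\ref{prop:thick} is at most $\eta/2$.

Let $Q$ be a cube of level $j\in\Jc_n$ with $j\le n-k$. By (Cross) and $p\le p_c$, with probability at least $\eta$ every cluster that meets $Q$ has diameter at most $2A2^j$. The event
\[F(Q):=\{Q\text{ is $(\e,2A2^j)$-stiff}\}\]
therefore has probability at least $\eta/2$. It depends only on the edges within distance $2A2^j$ of $Q$. When it occurs, the cube of level $j+k$ that contains $Q$ is $(\e',2^n)$-stiff with $\e'=2^{-dk}\e$, as the same measures satisfy~\eqref{eq:frost} and~\eqref{eq:spread} for that cube.

Fix $x\in Q_*$. For each $j$ as above, choose a cube $Q^{(j)}\subset Q_{j+k}(x)$ of level $j$ at distance at least $2^{j+k-1}-2^j$ from $x$. Then $F(Q^{(j)})$ depends only on the edges in the annulus
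\[\{y:2^{j+k-2}\le|y-x|\le2^{j+k+1}\}.\]
These annuli are disjoint when $j$ ranges over one residue class modulo $4$. For large $n$, one such class contains at least $cn$ of our levels. Thus $N(x)$, defined with $\e'$ in place of~$\e$, dominates a sum of $cn$ independent Bernoulli variables with parameter $\eta/2$. It follows that $\E[e^{-(\e')^{11}N(x)}]\le e^{-cn}$, and Proposition~\ref{prop:gain} gives $\sigma\ge\Lambda^c$ for large $\Lambda$.\qed

\end{document}
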